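\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bd}{B_d}
\newcommand{\spd}{\partial B_d}
\newcommand{\hol}{\mathcal{H}ol}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Reverse Carleson measures and densities in the ball]
{Reverse Carleson measures and density theorems for Bergman spaces in the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A^p_\alpha$, $0<p<\infty$, $\alpha>-1$, be a Bergman space in the unit ball of $\C^d$. We characterize the Carleson measures for $A^p_\alpha$ that satisfy the reverse Carleson inequality, and also the interpolating sets. Each criterion compares $(\alpha+1)/p$ with a density defined by an extremal problem in $H^p$; for sets in the disc this is Seip's theorem. We then prove that for $d\ge2$ the density obtained by counting points has no critical value, so that the ball has no Nyquist rate. The least density of a sampling set with condition number $\kappa$ has exact order $\kappa^{-(d-1)/(d+\alpha)}$, and the greatest density of an interpolating set with constant $\kappa$ has exact order $(\log\kappa)^{d-1}$.
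\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bergman spaces and reverse Carleson measures}

Let $\bd$ be the open unit ball of $\C^d$, and let $v$ and $\sigma$ be the normalized Lebesgue measures on $\bd$ and $\spd$. Fix $0<p<\infty$ and $\alpha>-1$, and put
\[
\delta(z)=1-|z|^2,\qquad k=d+1+\alpha .
\]
The Bergman space $A^p_\alpha$ is formed by the functions $f\in\hol(\bd)$ with
\[
\|f\|_\alpha^p=\int_{\bd}|f|^p\delta^\alpha\,dv<\infty .
\]
A positive Borel measure $\mu$ on $\bd$ is a \emph{Carleson measure} for $A^p_\alpha$ if $\|f\|_{L^p(\mu)}\le C\|f\|_\alpha$ for all $f\in A^p_\alpha$. It is a \emph{reverse Carleson measure} if $\|f\|_\alpha\le C\|f\|_{L^p(\mu)}$ for all such $f$. A measure with both properties is called \emph{sampling}. We call it \emph{$\kappa$-sampling} if, for some $c>0$,
\begin{equation}\label{e_samp}
c\|f\|_\alpha^p\le\int|f|^p\,d\mu\le\kappa c\|f\|_\alpha^p,\qquad f\in A^p_\alpha .
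\end{equation}
Let $\Lambda\subset\bd$ be a nonempty set without limit points in $\bd$, and let $\nu_\Lambda$ be its counting measure. We say that $\Lambda$ is ($\kappa$-)sampling if the measure $\delta^k\nu_\Lambda$ is. The set $\Lambda$ is \emph{$\kappa$-interpolating} if, whenever $\sum_{a\in\Lambda}|c_a|^p\delta(a)^k\le1$, there is a function $f$ with $\|f\|^p_\alpha\le\kappa$ and $f(a)=c_a$ on $\Lambda$. It is \emph{interpolating} if this holds for some $\kappa$.

Reverse Carleson measures for Hardy spaces were described by A.~Hartmann, X.~Massaneda, A.~Nicolau and J.~Ortega-Cerd\`a \cite{HMNO}. E.~Doubtsov, A.~Tselishchev and I.~Vasilyev \cite{DTV} treated Besov and Triebel--Lizorkin spaces of nonnegative smoothness and asked for extensions to several variables; see also \cite{Dou}. In these results either the boundary part of the measure decides the question or there are no reverse Carleson measures at all. The space $A^p_\alpha$ belongs to the same scales, but it has the negative smoothness $-(\alpha+1)/p$. Here the measure may sit on a discrete set inside the domain, and the problem is to say how large this set has to be. Its study goes back to D.~Luecking \cite{Lu85}, who later described the sampling measures in the disc through their weak limits \cite{Lu00}.

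For sets in the disc the answer is a theorem of K.~Seip \cite{Se}. Let $\ph_z$ be the involutive automorphism of $\bd$ that exchanges $0$ and $z$. Put $\rho(z,w)=|\ph_z(w)|$, $B(z,r)=\{w:\rho(z,w)<r\}$ and
\[
\tau(z,w)=1-\rho(z,w)^2=\frac{\delta(z)\delta(w)}{|1-\ip zw|^2}.
\]
A set is \emph{$\eta$-separated} if $\rho(a,b)\ge\eta>0$ for its distinct points $a,b$. The lower \emph{counting density} of $\Lambda$ is
\[
D^-(\Lambda)=\liminf_{r\to1}\ \inf_{z\in\bd}\ \frac{1}{2d\log\frac1{1-r}}\sum_{a\in\Lambda\cap B(z,r)}\tau(z,a)^d ,
\]
and $D^+(\Lambda)$ is defined in the same way with $\limsup$ and $\sup$. Up to a constant factor, these are averaged numbers of points per unit of invariant volume. For $d=1$, a separated set is sampling if and only if $D^->(\alpha+1)/p$, and it is interpolating if and only if $D^+<(\alpha+1)/p$; see \cite{DS,HKZ} for general $p$.

For $d\ge2$ a dense set may lie on a hypersurface, so one does not expect counting alone to give sufficient conditions. Necessary conditions, however, usually do survive in several variables. There is a critical density, the \emph{Nyquist rate}, which lies below the density of every sampling set and above that of every interpolating set. This holds for Paley--Wiener spaces \cite{La}, for weighted Fock spaces in $\C^d$ \cite{Li,GHOR}, and for Bergman spaces with exponential weights in $\bd$ \cite{HWZ}. It also holds in $A^2_\alpha$ itself, in every dimension, if one considers only orbits of cocompact groups of automorphisms \cite{RV}. For arbitrary sets and measures in $\bd$, several necessary or sufficient conditions can be found in \cite{JMT,MM,CP}. To our knowledge, no density characterization has been available, and the existence of a Nyquist rate has been neither proved nor disproved. The usual proofs compare dimensions over large balls and neglect a boundary layer, whereas in the Bergman metric this layer carries a fixed share of the volume.

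\subsection{New results and organization of the paper}

We settle both questions for all $p$ and $\alpha$. Section~\ref{s_aux} contains auxiliary estimates.

In Section~\ref{s_char}, we extend Seip's theorem to the ball. The sum in the definition of $D^\pm$ is replaced by the logarithm of the least $H^p$-norm of a function that equals $1$ at the centre and vanishes at the given points. For $p=2$ this norm is expressed by two explicit determinants. The resulting densities characterize sampling measures and interpolating sets (Theorem~\ref{t_char}).

In Sections~\ref{s_samp} and~\ref{s_interp}, we prove that there is no Nyquist rate for $d\ge2$, and we find the sharp laws that replace it. For large $\kappa$, and for either choice of the sign,
\begin{align*}
\inf\{D^\pm(\Lambda):\Lambda\text{ is $\kappa$-sampling}\}&\asymp\kappa^{-\frac{d-1}{d+\alpha}},\\
\sup\{D^\pm(\Lambda):\Lambda\text{ is $\kappa$-interpolating}\}&\asymp(\log\kappa)^{d-1}
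\end{align*}
(Theorems~\ref{t_samp} and~\ref{t_interp}). Thus each Bergman space has arbitrarily sparse sampling sets and arbitrarily dense interpolating sets. Both exponents vanish exactly when $d=1$.

In Section~\ref{s_rot}, we show that another way of counting would not help: an interpolating set can be turned into a sampling set by rotating arbitrarily small clusters about their centres. Section~\ref{s_rem} contains remarks and two open problems.

\subsection*{Notations}
We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. Unless stated otherwise, constants depend only on $d,p,\alpha$. The numbers $k',k_1,k_2$ correspond to $\alpha',\alpha_1,\alpha_2$ as $k$ does to $\alpha$. Finally, $M_p^p(f,r)=\int_{\spd}|f(r\zeta)|^p\,d\sigma(\zeta)$.

\section{Auxiliary estimates}\label{s_aux}

\subsection{Standard facts}

The facts in this subsection can be found in \cite{Ru,Zh}. The measure $d\lambda=\delta^{-d-1}dv$ and the metric $\rho$ are invariant under automorphisms, and $\|f\|_\alpha^p=\int|f|^p\delta^k\,d\lambda$. The measure $\delta^k\nu$ is a Carleson measure for $A^p_\alpha$ if and only if
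\[
\|\nu\|_*=\sup_{z}\nu(B(z,1/2))<\infty .
\]
Let $\nu_z$ be the image of $\nu$ under $\ph_z$. The function
\[
U_zf(w)=f(\ph_z(w))\,\delta(z)^{k/p}(1-\ip wz)^{-2k/p}
\]
satisfies $|U_zf|^p\delta^k=(|f|^p\delta^k)\circ\ph_z$. Hence sampling and interpolation constants do not change when $\nu$ and $\Lambda$ are replaced by $\nu_z$ and $\ph_z(\Lambda)$. We refer to this as \emph{invariance}.

If $\rho(z,z')\le r<1$, then $\delta(z)\asymp\delta(z')$ and $|1-\ip zw|\asymp|1-\ip{z'}w|$ for all $w$, with constants depending on $r$. For $r=1/2$ we have $1-|z'|\le3(1-|z|)$. If $f$ is holomorphic and $\rho(z,z')\le1/4$, then
\begin{equation}\label{e_osc}
|f(z)-f(z')|^p\lesssim\rho(z,z')^p\int_{B(z,1/2)}|f|^p\,d\lambda .
\end{equation}
In particular, a $\kappa$-interpolating set is $\eta$-separated with $\eta=\eta(\kappa)$. The sub-mean inequality and Fubini's theorem give
\begin{gather}
\int_X|f|^p\delta^k\,d\nu\lesssim\|\nu\|_*\int_{\{\rho(\cdot,X)<1/2\}}|f|^p\delta^\alpha\,dv,\label{e_carl}\\
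\int\sup_{B(z,r)}|f|^p\;\delta(z)^k\,d\lambda(z)\le C(r)\|f\|^p_\alpha .\label{e_max}
\end{gather}
Since integral means increase,
\begin{equation}\label{e_means}
M_p^p(f,r)\lesssim(1-r)^{-\alpha-1}\|f\|^p_\alpha .
\end{equation}
If $\xi,\xi'\in\spd$ and $\ip\xi{\xi'}\ge0$, then the formula for $\tau$ yields
\begin{equation}\label{e_lines}
\rho(s\xi,s\xi')^2\le\frac{2(1-\ip\xi{\xi'})}{1-s^2},\qquad 0\le s<1 .
\end{equation}
We shall also use the Forelli--Rudin estimate \cite[Proposition 1.4.10]{Ru}
\begin{equation}\label{e_FR}
\int\frac{\delta(z)^t\,dv(z)}{|1-\ip zw|^{d+1+t+c}}\le C(t,c)\,\delta(w)^{-c},\qquad t>-1,\ c>0 .
\end{equation}

\subsection{Kernel estimates}

For $\eta>0$ put
\[
K(z,w)=\frac{\delta(w)}{1-\ip zw},\qquad \omega_\eta(z,w)=|K(w,z)|^{d+1}\tau(z,w)^\eta .
\]
Then $\omega_\eta(z,z)=1$, and \eqref{e_FR} implies
\begin{equation}\label{e_omega}
\int\omega_\eta(z,w)\,d\nu(z)\le C(\eta)\|\nu\|_*,\qquad w\in\bd .
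\end{equation}

\begin{lem}\label{l_schur}
Let $\gamma=(\alpha+1)/(2p)$ and let $N=N(d,p,\alpha)$ be a large integer. For a $\frac12$-separated set $\{w_i\}$ and numbers $c_i\ge0$, put
\[
S(z)=\sum_ic_i|K(z,w_i)|^N\tau(z,w_i)^{-\gamma}.
\]
Then $\int S^p\delta^{k'}d\nu\lesssim\|\nu\|_*\sum_ic_i^p\delta(w_i)^{k'}$, uniformly for $|\alpha'-\alpha|\le(\alpha+1)/4$.
\end{lem}

\begin{proof}
The values of $S$ on any ball $B(z,1/2)$ are comparable, so we may take $\nu=\lambda$. We have $S=\delta^{-\gamma}\sum_ic_i\delta(w_i)^\gamma|K(\cdot,w_i)|^{N-2\gamma}$, and $t=\alpha'-p\gamma$ stays in a compact subset of $(-1,\infty)$. If $p\le1$, take the $p$-th power termwise and use \eqref{e_FR}. If $p>1$, the operator $g\mapsto\int|K(\cdot,w)|^{N-2\gamma}g(w)\,d\lambda(w)$ is bounded on $L^p(\delta^tdv)$ for $0<t+1<p(N-2\gamma-d)$, by \eqref{e_FR} and the Schur test \cite[Theorem 2.10]{Zh}. Apply it to the function that equals $c_i\delta(w_i)^\gamma$ on $B(w_i,1/4)$ and vanishes off these balls.
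\end{proof}

\subsection{Jensen's formula}

Let $\widetilde\Delta=\delta(z)\big(\sum_i\partial_i\bar\partial_i-\sum_{i,j}z_i\bar z_j\partial_i\bar\partial_j\big)$ be the invariant Laplacian. With $f\in\hol(\bd)$, $f\not\equiv0$, we associate the positive measure $Z_f=d^{-1}(\widetilde\Delta\log|f|^2)\,\lambda$. The next lemma is the invariant form of the classical inequalities of Lelong and Jensen.

\begin{lem}\label{l_jensen}
If $f(a)=0$, then $Z_f(B(a,r))\ge(r^2/(1-r^2))^{d-1}$. If $f(0)=1$, then
\[
\int\big(\delta^d-(1-r^2)^d\big)_+\,dZ_f\le2d\log M_p(f,r).
\]
\end{lem}

\begin{proof}
Let $u(x)$ be the mean of $\log|f|^2$ over the sphere $|z|^2=x$. It is an increasing convex function of $\log x$. Writing the radial part of $\widetilde\Delta$ in divergence form, we get
\[
Z_f(B(0,\sqrt x))=x^d(1-x)^{1-d}u'(x),
\]
where $u'$ is the left derivative. If $f(0)=0$, then $u(x)\le\log x+O(1)$ as $x\to0$, so $xu'(x)\ge1$. This proves the first claim for $a=0$, and hence for all $a$. The integral in the second claim equals $d\int_0^{r^2}x^du'(x)\,dx$, which is at most $d\,u(r^2)\le2d\log M_p(f,r)$.
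\end{proof}

\section{Sampling measures and interpolating sets}\label{s_char}

\subsection{Main definitions and formulation of the result}

For a finite set $Y\subset B(0,r)\setminus\{0\}$, put
\[
e_p(Y,r)=\inf\{M_p(f,r):f\in\hol(\bd),\ f(0)=1,\ f|_Y=0\}.
\]
If $d=1$, then $e_p(Y,r)=\prod_{a\in Y}r/|a|$. If $p=2$, then Gram's formula gives
\[
e_2(Y,r)^2=\frac{\det[G_{ab}]_{a,b\in Y}}{\det[G_{ab}-1]_{a,b\in Y}},\qquad G_{ab}=\Big(1-\frac{\ip ab}{r^2}\Big)^{-d}.
\]
For a separated set $\Lambda$, let $\Lambda_{z,r}=\{\ph_z(a):a\in\Lambda,\ 0<\rho(z,a)<r\}$ and
\[
\E_p^-(\Lambda)=\liminf_{r\to1}\inf_{z\notin\Lambda}\frac{\log e_p(\Lambda_{z,r},r)}{\log\frac1{1-r}},\qquad
\E_p^+(\Lambda)=\limsup_{r\to1}\sup_{z\in\Lambda}\frac{\log e_p(\Lambda_{z,r},r)}{\log\frac1{1-r}} .
\]
For a measure $\nu$ with $\|\nu\|_*<\infty$, we replace the vanishing condition by a penalty:
\begin{gather*}
E_p(\nu,r)^p=\lim_{T\to\infty}\ \inf_{z\in\bd}\ \inf_{f(0)=1}\Big(M_p^p(f,r)+T\int_{B(0,r)}|f|^p\,d\nu_z\Big)\in[1,\infty],\\
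\E_p^-(\nu)=\liminf_{r\to1}\frac{\log E_p(\nu,r)}{\log\frac1{1-r}} .
\end{gather*}
The two definitions agree for $\nu=\nu_\Lambda$. Indeed, fix $r$ and let the penalized expression stay bounded as $T\to\infty$. Then $f$ is uniformly small on $\ph_z(\Lambda)\cap B(0,r)$. This set stays away from $0$ and has boundedly many separated points. So we can make $f$ vanish on it by subtracting a small polynomial that is zero at the origin.

None of these densities depends on $\alpha$.

\begin{theorem}\label{t_char}
Let $d\ge1$, $0<p<\infty$ and $\alpha>-1$.
\begin{enumerate}
\item[(i)] A Carleson measure $\delta^k\nu$ is a reverse Carleson measure for $A^p_\alpha$ if and only if $\E_p^-(\nu)>(\alpha+1)/p$. In particular, a separated set $\Lambda$ is sampling if and only if $\E_p^-(\Lambda)>(\alpha+1)/p$.
\item[(ii)] A set $\Lambda$ is interpolating for $A^p_\alpha$ if and only if it is separated and $\E_p^+(\Lambda)<(\alpha+1)/p$.
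\end{enumerate}
\end{theorem}

The proof follows the scheme of stability and localization that goes back to Beurling and is used in \cite{Se,Lu00}. In the disc, interpolation has also been described by Bergman extremal functions \cite{SS}. In this section the constants may depend on $\nu$ and $\Lambda$.

\subsection{Two lemmas}

The first lemma is responsible for the strict inequalities; for interpolation, compare \cite{JMT}. We use the usual iteration principle: if all data of norm $1$ can be matched, up to an error of norm at most $1/2$, by functions of bounded norm, then a geometric series gives exact interpolation.

\begin{lem}\label{l_open}
If $\delta^k\nu$ is sampling for $A^p_\alpha$, then $\delta^{k'}\nu$ is sampling for $A^p_{\alpha'}$ for some $\alpha'>\alpha$. If $\Lambda$ is interpolating for $A^p_\alpha$, then it is interpolating for $A^p_{\alpha'}$ for some $\alpha'\in(-1,\alpha)$.
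\end{lem}

\begin{proof}
Let $\alpha_1>\alpha_2$ be close to $\alpha$, let $\eta=(\alpha_1-\alpha_2)/p$, and let $f\in A^p_{\alpha_1}$. The reproducing formula reads $f=c_N\int K(\cdot,w)^Nf(w)\,d\lambda(w)$. Put
\[
F=c_N\int K(\cdot,w)^N\delta(w)^\eta f(w)\,d\lambda(w).
\]
Since $|\log(\delta(z)/\delta(w))|\le\log(4/\tau(z,w))$, we have
\[
|\delta(w)^\eta-\delta(z)^\eta|\lesssim\eta\,\delta(w)^\eta\,\tau(z,w)^{-\gamma}.
\]
Apply Lemma~\ref{l_schur} to a maximal $\frac12$-separated set, with $c_i=\sup_{B(w_i,1/2)}\delta^\eta|f|$. Together with \eqref{e_max}, it gives
\begin{equation}\label{e_comm}
\int|F-\delta^\eta f|^p\delta^{k_2}\,d(\lambda+\nu)\lesssim\eta^p\|f\|^p_{\alpha_1}.
\end{equation}
For the first claim take $\alpha_2=\alpha$. Using \eqref{e_comm} twice, we obtain
\[
\|f\|_{\alpha_1}^p\lesssim\|F\|_\alpha^p+\eta^p\|f\|^p_{\alpha_1}\lesssim\int|f|^p\delta^{k_1}d\nu+\eta^p\|f\|^p_{\alpha_1},
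\]
and the last term is absorbed when $\eta$ is small. For the second claim take $\alpha_1=\alpha$ and $\nu=\nu_\Lambda$. Given data with $\sum|c_a|^p\delta(a)^{k_2}=1$, choose $f$ with $f(a)=c_a\delta(a)^{-\eta}$ and $\|f\|_\alpha\lesssim1$. By \eqref{e_comm}, $\|F\|_{\alpha_2}\lesssim1$ and $F$ matches the data up to $O(\eta)$. Now iterate.
\end{proof}

The second lemma passes from the ball $B(0,r)$ to the whole of $\bd$.

\begin{lem}\label{l_cut}
Let $f\in\hol(\bd)$ and $0<h=1-r<1/24$. There is $F\in\hol(\bd)$ such that $F(0)=f(0)$, $\sup_{s<1}M_p(F,s)\lesssim M_p(f,r)$, and
\[
\int|F|^p\delta^k\,d\nu\le C\int_{B(0,r)}|f|^p\,d\nu+C\|\nu\|_*\,h^{\alpha+1}M_p^p(f,r)
\]
for every $\nu$, where $C=C(d,p,\alpha)$.
\end{lem}

\begin{proof}
Fix an integer $n>(\alpha+1)/p$ and put
\[
G(z)=\sum_{l=0}^n(-1)^l\binom nlf(r^lz),\qquad F=f-G .
\]
Then $G(0)=0$, and $F$ contains only the terms with $l\ge1$. This gives the first two properties.

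The value $G(z)$ is an $n$-th difference of $x\mapsto f(e^{-x}z)$ with step $\log(1/r)$. Hence $|G(z)|\lesssim h^n\sup_{0<y\le1}|\mathcal R^nf(yz)|$, where $\mathcal R$ is the radial derivative. On each slice we apply the Hardy--Littlewood inequalities for the radial maximal function and for the means of derivatives, which hold for all $p>0$ (see \cite[Chapters 1 and 5]{Du}). We get $M_p(G,s)\lesssim h^n(r-s)^{-n}M_p(f,r)$ for $s<r$. Also, $M_p(G,s)\lesssim M_p(f,r)$. Therefore
\[
M_p(G,s)\lesssim\Big(\frac h{1-s}\Big)^nM_p(f,r),\qquad s<r .
\]
It follows that both $\int_{|z|<r}|G|^p\delta^\alpha dv$ and $\int_{|z|\ge1-12h}|F|^p\delta^\alpha dv$ are at most $Ch^{\alpha+1}M_p^p(f,r)$. It remains to apply \eqref{e_carl} to $G$ on $\{|z|<1-4h\}$ and to $F$ on the complement of this set.
\end{proof}

\subsection{Proof of Theorem~\ref{t_char}}

\subsubsection{Sampling, necessity}
Take $\alpha'>\alpha$ from Lemma~\ref{l_open}. Let $z\in\bd$ and $f(0)=1$, and let $F$ be given by Lemma~\ref{l_cut} for $\alpha'$. By invariance,
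\[
1\lesssim\|F\|_{\alpha'}^p\lesssim\int|F|^p\delta^{k'}d\nu_z\lesssim\int_{B(0,r)}|f|^p\,d\nu_z+(1-r)^{\alpha'+1}M_p^p(f,r).
\]
Thus $E_p(\nu,r)^p\gtrsim(1-r)^{-\alpha'-1}$, and $\E_p^-(\nu)\ge(\alpha'+1)/p$.

\subsubsection{Sampling, sufficiency}
Suppose that the reverse inequality fails. Then there are $f_n$ for which $\Phi_n=|f_n|^p\delta^k$ satisfies $\int\Phi_n\,d\lambda=1$ and $\int\Phi_n\,d\nu\le1/n$. Fix $\eta>0$. By \eqref{e_omega} and Fubini's theorem, there are points $z_n$ with $\Phi_n(z_n)>0$ and
\[
\int\omega_\eta(z_n,\cdot)\,\Phi_n\,d(\lambda+n\nu)\le C(\eta)\Phi_n(z_n).
\]
The function $\omega_\eta(z_n,\cdot)\Phi_n/\Phi_n(z_n)$ equals $1$ at $z_n$ and has the form $|h_n|^p\delta^{k+\eta}$ with $h_n$ holomorphic. Apply to $h_n$ the operator $U_{z_n}$ of the space $A^p_{\alpha+\eta}$, and multiply by a unimodular constant. We obtain $g_n$ with
\[
g_n(0)=1,\qquad\|g_n\|^p_{\alpha+\eta}\le C(\eta),\qquad\int|g_n|^p\delta^{k+\eta}\,d\nu_{z_n}\le C(\eta)/n .
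\]
For fixed $r$ and $T$ the penalty term of $g_n$ tends to zero. So \eqref{e_means} gives $E_p(\nu,r)^p\le C(\eta)(1-r)^{-\alpha-\eta-1}$. As $\eta$ is arbitrary, $\E_p^-(\nu)\le(\alpha+1)/p$.

\subsubsection{Interpolation, necessity}
We know that $\Lambda$ is separated. Take $\alpha'<\alpha$ from Lemma~\ref{l_open}. By invariance, for each $a\in\Lambda$ there is $f$ with $\|f\|_{\alpha'}\lesssim1$ that equals $1$ at the origin and vanishes on the rest of $\ph_a(\Lambda)$. By \eqref{e_means}, $\E_p^+(\Lambda)\le(\alpha'+1)/p$.

\subsubsection{Interpolation, sufficiency}
Choose $\alpha'<\alpha$ with $0\le\E_p^+(\Lambda)<(\alpha'+1)/p$, and put $\eta=(\alpha-\alpha')/p$. Let $\eps>0$. Take $r$ close to $1$, and apply Lemma~\ref{l_cut}, for $\alpha'$, to almost extremal functions for $e_p(\Lambda_{a,r},r)$. We get functions $F_a$, $a\in\Lambda$, with
\[
F_a(0)=1,\qquad\|F_a\|_{\alpha'}\le C(\eps),\qquad\sum_{b\in\ph_a(\Lambda)\setminus\{0\}}|F_a(b)|^p\delta(b)^{k'}\le\eps .
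\]
Put $G_a=(F_a\circ\ph_a)K(\cdot,a)^{2k/p+d+1}$ and $\Psi_a=(|F_a|^p\delta^{k'})\circ\ph_a$. Then $G_a(a)=1$ and $|G_a|^p\delta^k=\delta(a)^k\Psi_a\,\omega_\eta(a,\cdot)^p$. By \eqref{e_omega}, for any $\Lambda'\subset\Lambda$,
\[
\Big(\sum_{a\in\Lambda'}|c_aG_a|\Big)^p\delta^k\le C\sup_{a\in\Lambda'}|c_a|^p\delta(a)^k\Psi_a\le C\sum_{a\in\Lambda'}|c_a|^p\delta(a)^k\Psi_a ,
\]
where $C$ does not depend on $\eps$. Let $\sum|c_a|^p\delta(a)^k=1$ and $f=\sum c_aG_a$. Integration against $\lambda$, with $\Lambda'=\Lambda$, bounds $\|f\|_\alpha$. Evaluating at $b\in\Lambda$, with $\Lambda'=\Lambda\setminus\{b\}$, and summing over $b$, we get $\sum_b|f(b)-c_b|^p\delta(b)^k\le C\eps$. Choose $\eps$ small and iterate. \qed

\subsection{A sufficient counting condition}

\begin{cor}\label{c_suff}
Suppose that the balls $B(a,s)$, $a\in\Lambda$, are pairwise disjoint and that
\[
D^-(\Lambda)>\frac{\alpha+1}p\cdot\frac{(1+s)^{2d-1}}{(1-s)\,s^{2d-2}} .
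\]
Then $\Lambda$ is sampling for $A^p_\alpha$.
\end{cor}

\begin{proof}
Let $z\notin\Lambda$, $f(0)=1$ and $f=0$ on $\Lambda_{z,r}$. On $B(a,s)$ we have $\delta\ge\frac{1-s}{1+s}\delta(a)$. Fix $0<\eps<1$. By Lemma~\ref{l_jensen},
\[
2d\log M_p(f,r)\ge(1-\eps^d)\Big(\frac{1-s}{1+s}\Big)^d\Big(\frac{s^2}{1-s^2}\Big)^{d-1}\sum\delta(a)^d ,
\]
where the sum runs over the points $a\in\ph_z(\Lambda)$ with $\eps\frac{1-s}{1+s}\delta(a)>1-r^2$. Letting $r\to1$ and then $\eps\to0$, we obtain $\E_p^-(\Lambda)>(\alpha+1)/p$.
\end{proof}

\section{The least density of a sampling set}\label{s_samp}

\subsection{Formulation of the result}

From now on $d\ge2$.

\begin{theorem}\label{t_samp}
There are constants $C$ and $\kappa_0$, depending only on $d,p,\alpha$, such that the following holds for all $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(i)] If $\Lambda$ carries a $\kappa$-sampling measure, then $D^-(\Lambda)\ge C^{-1}\kappa^{-\frac{d-1}{d+\alpha}}$.
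\item[(ii)] There is a $C^{-1}$-separated $\kappa$-sampling set $\Lambda$ with $D^+(\Lambda)\le C\kappa^{-\frac{d-1}{d+\alpha}}$.
\end{enumerate}
\end{theorem}

The closest precedent for (ii) that we know is due to Massaneda and Thomas \cite{MT}. For $d\ge2$ they found sequences that determine the norm of $H^\infty(\bd)$ although their admissible accumulation set has measure zero.

\subsection{The lower bound}

Let $\mu=\delta^k\nu$ be carried by $\Lambda$ and satisfy \eqref{e_samp} with $c=1$. Put $m_a=\nu(\{a\})/\|1\|_\alpha^p$. Testing on $U_z1$ gives $\sum_am_a\tau(z,a)^k\le\kappa$. So $m_a\le\kappa$ and $\|\nu\|_*\lesssim\kappa$. We claim that
\begin{equation}\label{e_key}
\sum_{a\in\Lambda}\min\big\{\tau(z,a),\,m_a\tau(z,a)^k\big\}\ge\min\{2^{-1},2^{-p/2}\},\qquad z\in\bd .
\end{equation}
By invariance we may take $z=0$. The set $Y=\{a\in\Lambda:m_a\delta(a)^k\ge\delta(a)\}$ is finite. If $\sum_Y\delta(a)\ge1/2$, there is nothing to prove. Otherwise $\prod_Y|a|^2\ge1/2$. The function
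\[
f(w)=\prod_{a\in Y}\frac{|a|-\ip w{a/|a|}}{1-\ip wa}
\]
is bounded by $1$ and vanishes on $Y$. Hence
\[
2^{-p/2}\le|f(0)|^p\le\|f\|_\alpha^p/\|1\|_\alpha^p\le\sum_{a\notin Y}m_a\delta(a)^k ,
\]
which proves \eqref{e_key}.

Integrate \eqref{e_key} over $B(0,r)$ against $\delta^d\,d\lambda$. The total mass is asymptotic to $d\log\frac1{1-r}$. The mean of $\delta(\ph_a(u))^d$ over the sphere $|u|=s$ equals
\[
\delta(a)^d(1-s^2)^d(1-s^2|a|^2)^{-d}\le\delta(a)^d .
\]
So the substitution $z=\ph_a(u)$ shows that a point $a$ contributes at most
\[
d\,\delta(a)^d\int_0^1\min\{x,\kappa x^k\}\frac{dx}{x^{d+1}}\lesssim\kappa^{\frac{d-1}{k-1}}\delta(a)^d .
\]
We use this bound when $|a|<r$. For the other points let $\eta=(\alpha+1)/2$, and note that $\delta^d\le(1-r)^{-\eta}\delta^{d+\eta}$ on $B(0,r)$. By \eqref{e_FR}, their total contribution is at most
\[
(1-r)^{-\eta}\sum_{|a|\ge r}m_a\int\tau(\cdot,a)^k\delta^{d+\eta}\,d\lambda\lesssim(1-r)^{-\eta}\int_{|w|\ge r}\delta^{d+\eta}\,d\nu\lesssim\|\nu\|_*\lesssim\kappa .
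\]
Thus, for $r$ close to $1$,
\[
\log\frac1{1-r}\lesssim\kappa^{\frac{d-1}{d+\alpha}}\sum_{a\in\Lambda\cap B(0,r)}\delta(a)^d+\kappa .
\]
The same holds for every $\ph_z(\Lambda)$, and (i) follows.

\subsection{Construction of a sparse set}

The idea is that circular means increase along each complex line through the origin. Samples can therefore be moved towards the boundary without adding new lines.

\subsubsection{Step 1: reduction to complex lines}
The quantity $(1-|\ip\zeta\xi|^2)^{1/2}$ is a metric on the space of complex lines through $0$, and a ball of radius $t\le1$ has normalized measure $t^{2d-2}$. Let $\eta>0$ be small. Choose finite sets $X_0\subset X_1\subset\dots\subset\spd$, where $X_j$ is maximal under the condition $1-|\ip\zeta\xi|^2\ge\eta^22^{-j}$ for distinct $\zeta,\xi\in X_j$. Write $f_\zeta(x)=f(x\zeta)$, $x\in B_1$.

Split $\spd$ into cells indexed by $\zeta\in X_j$, invariant under multiplication by unimodular scalars, on which $1-|\ip\zeta\xi|^2<\eta^22^{-j}$. Each cell has measure at most $2^{-j(d-1)}$. For $\xi$ in the cell of $\zeta$, let $\xi'$ be the unimodular multiple of $\zeta$ with $\ip\xi{\xi'}>0$. If $2^{-j-1}<1-s\le2^{-j}$, then $\rho(s\xi,s\xi')\le2\eta$ by \eqref{e_lines}. Integrating \eqref{e_osc} in polar coordinates, we obtain for every polynomial $f$
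\begin{equation}\label{e_step1}
\|f\|^p_\alpha\le C\sum_{j\ge0}2^{-j(k-1)}\sum_{\zeta\in X_j}M_p^p(f_\zeta,1-2^{-j-1})+C\eta^p\|f\|^p_\alpha ,
\end{equation}
with $C$ independent of $\eta$.

\subsubsection{Step 2: sampling on an annulus}
Let $\Gamma$ be a maximal $\eta$-separated subset of $B_1$. For a polynomial $g$ of one variable and $h<1/6$, let $I(g,h)$ be the area integral of $|g|^p\delta^{k-2}$ over $\{0<1-|x|<h\}$. By \eqref{e_osc} in dimension one,
\begin{equation}\label{e_step2}
I(g,h)\le C\sum_{x\in\Gamma,\ 1-|x|<2h}|g(x)|^p\delta(x)^k+C\eta^pI(g,3h).
\end{equation}
Since the means of $g$ increase, $I(g,3h)\lesssim I(g,h)$. We now fix $\eta$ so small that the last terms in \eqref{e_step1} and \eqref{e_step2} are absorbed.

\subsubsection{Step 3: moving towards the boundary}
Let $J$ be a large integer. For $\zeta\in X=\bigcup_jX_j$, let $j(\zeta)$ be the least $j$ with $\zeta\in X_j$. Put
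\[
\Lambda=\{x\zeta:\ \zeta\in X,\ x\in\Gamma,\ 1-|x|<2^{1-j(\zeta)-J}\}.
\]
By the monotonicity of the means,
\[
2^{-(j+J)(k-1)}M_p^p(f_\zeta,1-2^{-j-1})\lesssim I(f_\zeta,2^{-j-J})-I(f_\zeta,2^{-j-J-1}).
\]
Sum over $j\ge j(\zeta)$ and use Steps 1 and 2. This gives
\begin{equation}\label{e_step3}
\|f\|_\alpha^p\lesssim2^{J(k-1)}\sum_{\zeta\in X}I(f_\zeta,2^{-j(\zeta)-J})\lesssim2^{J(k-1)}\sum_{a\in\Lambda}|f(a)|^p\delta(a)^k .
\end{equation}
If $x\zeta,y\xi\in\Lambda$, where $\zeta\ne\xi$ and $j(\zeta)\le j(\xi)$, then
\[
|1-\ip{x\zeta}{y\xi}|\ge\eta^22^{-j(\xi)-1}\ge\eta^22^{J-2}(1-|y|).
\]
For large $J$ this forces $\rho(x\zeta,y\xi)>1/2$. Hence $\Lambda$ is $\eta$-separated. By \eqref{e_carl}, \eqref{e_step3} and the density of polynomials, $\Lambda$ is $C2^{J(k-1)}$-sampling.

\subsubsection{Step 4: counting}
Fix $z$ and $r$, and put $\eps=1-r^2$. We count the points $a=x\zeta\in\Lambda\cap B(z,r)$ with $2^{-i-1}<1-|x|\le2^{-i}$. They satisfy $\zeta\in X_{i+1-J}$ and
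\[
|1-\ip za|\le2^{-i}y_i,\qquad\text{where }y_i=(2^{i+1}\delta(z)/\eps)^{1/2}.
\]
The left-hand side is at least $\max\{2^{-i-1},\delta(z)/2\}$, so such points exist only if $1/2\le y_i\le4/\eps$. Since $1-|\ip z\zeta|\le2^{-i}y_i$, a comparison of volumes leaves $O((1+2^{-J}y_i)^{d-1})$ choices for $\zeta$. For each $\zeta$, the number $x$ lies in a Euclidean disc of radius $2^{1-i}y_i$, which leaves $O(y_i)$ choices. The $y_i$ form a geometric progression, and so
\[
\#(\Lambda\cap B(z,r))\lesssim(1-r^2)^{-1}+2^{-J(d-1)}(1-r^2)^{-d}.
\]
Thus the points with $2^{-l-1}<\tau(z,a)\le2^{-l}$ contribute $O(2^{-l(d-1)}+2^{-J(d-1)})$ to $\sum\tau(z,a)^d$. Summing over $l$, we get $D^+(\Lambda)\lesssim2^{-J(d-1)}$. To obtain (ii), take the largest $J$ with $C2^{J(k-1)}\le\kappa$. \qed

\section{The greatest density of an interpolating set}\label{s_interp}

\subsection{Formulation of the result}

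\begin{theorem}\label{t_interp}
There are constants $C$ and $\kappa_0$, depending only on $d,p,\alpha$, such that the following holds for all $\kappa\ge\kappa_0$.
\begin{enumerate}
\item[(i)] If $\Lambda$ is $\kappa$-interpolating, then $D^+(\Lambda)\le C(\log\kappa)^{d-1}$.
\item[(ii)] There is a $\kappa$-interpolating set $\Lambda$ with $D^-(\Lambda)\ge C^{-1}(\log\kappa)^{d-1}$.
\end{enumerate}
\end{theorem}

\subsection{Main lemma}

We bound the number of points of an interpolating set on a piece of a hypersurface. The bound has to be linear in the area, since it will be averaged. The proof is in the spirit of the interpolation determinants of transcendence theory \cite{Lau}.

\begin{lem}\label{l_main}
There is $r_0=r_0(d)\in(0,1/4)$ with the following property. Let $\Lambda$ be $\kappa$-interpolating, $\kappa\ge3$, and let $f\in\hol(\bd)$, $f\not\equiv0$, vanish on $\Lambda\cap B(z,r_0)$. Then
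\[
\#(\Lambda\cap B(z,r_0))\lesssim(\log\kappa)^{d-1}Z_f(B(z,1/2)).
\]
\end{lem}

\begin{proof}
We may take $z=0$. Put $Q=Z_f(B(0,1/2))$. By positivity, each of the measures $\partial_i\bar\partial_j\log|f|$ has total variation $O(Q)$ on $B(0,1/2)$.

We first remove a zero-free factor from $f$. On $B(0,1/2)$ write $\log|f|=G+H$, where $G\le0$ is the Newtonian potential of the Riesz mass in this ball and $H$ is harmonic. The $L^1$-norm of $G$ over the ball is $O(Q)$. The harmonic function $\partial_i\bar\partial_jH$ equals its convolution with a fixed smooth radial bump, so it is $O(Q)$ on $B(0,1/4)$. By the interior estimates for harmonic functions, the Taylor coefficient of $z^\beta\bar z^{\beta'}$ in $H$ has modulus at most $QC^{|\beta|+|\beta'|}$ whenever $\beta\ne0$ and $\beta'\ne0$. The remaining terms add up to the real part of a holomorphic function $h$. Hence $|H-\operatorname{Re}h|\lesssim Q$ on a ball $B(0,r_1)$, where $r_1<1/4$ depends only on $d$.

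Let $P_t$ be the polydisc of radius $t$ about $0$, and let $H^2(P_t)$ carry the normalized $L^2$-norm of its distinguished boundary $T_t$. Fix $s=s(d)$ with $\overline{P_{2s}}\subset B(0,r_1)$, and put $r_0=s/2$ and $g=fe^{-h}$. The mean of $\log|g|$ over $T_s$ is at least its mean over $P_s$. Therefore
\begin{equation}\label{e_norm}
\sup_{P_{2s}}\log|g|\le CQ,\qquad\int_{T_s}\log|g|\ge-CQ .
\end{equation}

Let $a_1,\dots,a_m$ be the points of $\Lambda\cap B(0,r_0)$. There are holomorphic functions $u_1,\dots,u_m$ with $u_i(a_i)=1$, $u_i(a_l)=0$ for $l\ne i$, and $|u_i|\le C\kappa^{1/p}$ on $P_{2s}$. For a positive integer $M$, consider also the $n\le M^d$ functions
\[
g_\beta=g\,z^\beta(2s)^{-|\beta|},\qquad|\beta|<M .
\]
Let $V_t$ be the square root of the Gram determinant of these $m+n$ functions in $H^2(P_t)$, and put $\Pi=\prod_{|\beta|<M}2^{-|\beta|}$.

The restriction map $H^2(P_{2s})\to H^2(P_s)$ has singular values $2^{-|\beta|}$. The product of the $m+n$ largest ones is at most $2^{-Mm}\Pi$. By Hadamard's inequality,
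\begin{equation}\label{e_up}
V_s\le2^{-Mm}\Pi\,V_{2s}\le2^{-Mm}\Pi\,e^{CQn}(C\kappa^{1/p})^m .
\end{equation}

For a lower bound, choose an $H^2(P_s)$-orthonormal basis $q_1,\dots,q_n$ of the polynomials of degree less than $M$ that diagonalizes the form $\int_{T_s}|gq|^2$. Then $\sum_l|q_l|^2=n$ on $T_s$. By Jensen's inequality and \eqref{e_norm}, the Gram determinant of the $g_\beta$ in $H^2(P_s)$ is
\[
\Pi^2\prod_{l=1}^n\int_{T_s}|g|^2|q_l|^2\ge\Pi^2\exp\Big(n\int_{T_s}\log|g|^2\Big)\ge\Pi^2e^{-2CQn}.
\]
Evaluation at $a_i$ has norm at most $C$ on $H^2(P_s)$. It equals $1$ on $u_i$ and annihilates the other $m+n-1$ functions. So $u_i$ lies at distance at least $1/C$ from their span, and $V_s\ge C^{-m}\Pi e^{-CQn}$.

Comparing this with \eqref{e_up}, we find
\[
m\,\big(M\log2-p^{-1}\log\kappa-C\big)\le CQM^d .
\]
Choose $M\asymp\log\kappa$ so that the expression in parentheses is at least $\log\kappa$.
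\end{proof}

\subsection{The upper bound}

Let $\Lambda$ be $\kappa$-interpolating. It is separated, so $\sum_\Lambda\delta(a)^k\le C(\kappa)$. Choose functions $g_i$ with $\|g_i\|_\alpha\le C(\kappa)$ such that $g_i(a)=\bar a_i/|a|^2$ for all $a=(a_1,\dots,a_d)\in\Lambda$ with $|a|\ge1/2$. Then $f=1-\sum_iz_ig_i$ vanishes at these points, and $f(0)=1$. Apply Lemma~\ref{l_jensen} at the radius $r'$ with $1-r'^2=(1-r^2)/2$. Together with \eqref{e_means}, it gives
\[
\int_{B(0,r)}\delta^d\,dZ_f\le C\log\frac1{1-r}+C(\kappa),\qquad 0<r<1 .
\]
Lemma~\ref{l_main} applies to $f$ at every $z$ with $|z|\ge3/4$. Integrate its conclusion against $\delta^d\,d\lambda$ over $3/4\le|z|<1-(1-r)/3$. By Fubini's theorem,
\[
\sum_{a\in\Lambda,\ 9/10\le|a|<r}\delta(a)^d\lesssim(\log\kappa)^{d-1}\int_{1-|w|>(1-r)/9}\delta^d\,dZ_f .
\]
The right-hand side is at most $C(\log\kappa)^{d-1}\log\frac1{1-r}+C(\kappa)$, and there are at most $C(\kappa)$ points with $|a|<9/10$. The same bounds hold for every $\ph_z(\Lambda)$, which proves (i).

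\subsection{Construction of a dense set}

For $a\in\bd\setminus\{0\}$, consider the hyperplane section
\[
H_a=\{w\in\bd:\ip wa=|a|^2\}=\{a+\delta(a)^{1/2}u:\ u\perp a,\ |u|<1\}.
\]
In this parametrization $1-\ip w{w'}=\delta(a)(1-\ip u{u'})$, so $H_a$ is $\rho$-isometric to $B_{d-1}$. We shall find many such sections on which holomorphic functions can be prescribed independently.

\subsubsection{Step 1: choice of the sections}

\begin{lem}\label{l_net}
Let $R\ge36$ and $\theta=1/(200R)$. There is a set $A\subset\bd\setminus\{0\}$ such that
\begin{enumerate}
\item[(a)] $\tau(z,w)\le8/R$ for $z\in H_a$, $w\in H_b$ and distinct $a,b\in A$;
\item[(b)] for every $\zeta\in\spd$ and $j\ge1$, there is $a\in A$ with $\delta(a)=\theta^{j+1}$ and $|1-\ip a\zeta|\le9\theta^j$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $q(z,w)=|1-\ip zw|^{1/2}$ satisfies the triangle inequality on the closed ball \cite[Proposition 5.1.2]{Ru}. For $z\in H_a$ we have $q(z,a)^2=\delta(a)\ge\delta(z)$.

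We select points one at a time, in stages $j=1,2,\dots$. At stage $j$ we add points $a$ with $\delta(a)=\theta^j$ for as long as possible, subject to the rule
\begin{equation}\label{e_rule}
q(a,w)^2\ge R\delta(a)\quad\text{for all $w\in H_b$ and all $b$ selected earlier.}
\end{equation}
Each stage is finite by compactness. If $a$ is selected after $b$, then
\begin{equation}\label{e_far}
q(z,w)\ge(\sqrt R-1)\,\delta(a)^{1/2},\qquad z\in H_a,\ w\in H_b .
\end{equation}
Since $\tau(z,w)\le2\delta(z)/q(z,w)^2$, this proves (a).

Suppose that (b) fails for $\zeta$ and $j$. Put $t=\theta^j$ and $W=\{w:q(w,\zeta)\le2\sqrt t\}$. No section from stage $j+1$ meets $W$, and by \eqref{e_far} at most one section from the earlier stages does. Call $a$ a \emph{candidate} if $\delta(a)=\theta t$ and $q(a,\zeta)^2\le t$. A candidate obeys \eqref{e_rule} for all sections that miss $W$, but it was not selected. So there is a single section $H_b$, with $T=\delta(b)\ge t$, such that for every candidate $a$ we have $q(a,w)^2<t/200$ at some $w\in H_b$.

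We may assume that $b=(c,0,\dots,0)$, $c>0$. Let $u=\ph_b(a)$ and $u'=\ph_b(w)$. Since $u'_1=0$, we have $|u_1|^2\le2|1-\ip u{u'}|$. Here
\[
u_1=\frac{c-a_1}{1-ca_1},\qquad1-\ip u{u'}=\frac{1-\ip aw}{1-ca_1},\qquad|1-ca_1|=q(a,b)^2\le4T .
\]
Hence every candidate satisfies
\begin{equation}\label{e_cand}
|a_1-c|\le\tfrac15\sqrt{tT}.
\end{equation}
Let $r^2=1-\theta t$. For the candidate $r\zeta$, \eqref{e_cand} gives $1-|\zeta_1|^2\ge T-\frac25T-\theta t\ge T/2$. Choose a unit vector $\xi\perp\zeta$ with $|\xi_1|^2=1-|\zeta_1|^2$. The two points
\[
r\big(\sqrt{1-t/2}\,\zeta\pm\sqrt{t/2}\,\xi\big)
\]
are candidates, and their first coordinates differ by at least $r\sqrt{tT}$. This contradicts \eqref{e_cand}.
\end{proof}

\subsubsection{Step 2: extension from the sections}
The next argument adapts the standard proof that widely separated points are interpolating; see \cite{Ro}.

\begin{lem}\label{l_ext}
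Let $R=R(d,p,\alpha)$ be large and let $A$ be given by Lemma~\ref{l_net}. If $g$ is holomorphic on each $H_a$, $a\in A$, and $\sum_a\delta(a)^k\sup_{H_a}|g|^p\le1$, then $g$ is the restriction of a function $f\in A^p_\alpha$ with $\|f\|_\alpha\lesssim1$.
\end{lem}

\begin{proof}
Let $V=\bigcup_{a\in A}H_a$, and let $\lambda_V$ be the measure on $V$ that equals the invariant measure of $B_{d-1}$ on each section. Choose a maximal $\frac12$-separated set $\{w_i\}\subset V$. The sets $V_i=V\cap B(w_i,1/2)$ cover $V$. Each lies in one section, and $\lambda_V(V_i)$ depends only on $d$. For $g$ holomorphic on $V$, put
\[
c_i=\sup_{V_i}|g|,\qquad\|g\|_V^p=\sum_ic_i^p\delta(w_i)^k .
\]
Since $\int_{H_a}\delta^k\,d\lambda_V=C\delta(a)^k$, the hypothesis gives $\|g\|_V\lesssim1$.

For any $g$ with $\|g\|_V<\infty$, define
\[
Lg(z)=c\int_VK(z,w)^Ng(w)\,d\lambda_V(w).
\]
We have $|g|\lesssim\delta^{-k/p}\|g\|_V$, and $N$ is large. So, for a suitable $c=c(d,N)$ and $z\in H_a$, the part of $Lg(z)$ coming from $H_a$ equals $g(z)$, by the reproducing formula in $B_{d-1}$. Let $S$ be as in Lemma~\ref{l_schur}. Then $|Lg|\lesssim S$ on $\bd$, and $|Lg-g|\lesssim R^{-\gamma}S$ on $V$ by property (a). Apply Lemma~\ref{l_schur} with $\lambda$ and with the counting measure of $\{w_i\}$. We get
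\[
\|Lg\|_\alpha\le C\|g\|_V,\qquad\|Lg-g\|_V\le CR^{-\gamma}\|g\|_V ,
\]
where $C$ does not depend on $R$. Take $R$ with $CR^{-\gamma}\le1/2$ and iterate.
\end{proof}

\subsubsection{Step 3: filling the sections}
Fix this set $A$. By property (b) and the triangle inequality for $q$, every $z\in\bd$ has a point $a\in A$ with $\tau(z,a)\gtrsim1$. In other words, $\#(A\cap B(z,r))\ge1$ for a fixed $r<1$ and all $z$. Integrating this inequality against $\tau(z_0,\cdot)^d\,d\lambda$ over large balls about an arbitrary point $z_0$, we see that $D^-(A)>0$.

Identify each $a^\perp$ unitarily with $\C^{d-1}$. For a finite set $Y\subset\{u\in\C^{d-1}:|u|\le1/2\}$, put
\[
\Lambda(Y)=\{a+\delta(a)^{1/2}u:\ a\in A,\ u\in Y\}.
\]
Then $D^-(\Lambda(Y))\gtrsim\#Y$. Suppose that all data on $Y$ of modulus at most $1$ are interpolated by polynomials bounded by $M$ on $B_{d-1}$. By Lemma~\ref{l_ext}, $\Lambda(Y)$ is $CM^p$-interpolating. In particular, $\Lambda(Y)$ is interpolating for every $Y$.

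Let $c=1/(2\sqrt d)$ and $Y=\{u:u_1^m=\dots=u_{d-1}^m=c^m\}$. Then $\#Y=m^{d-1}$, and discrete Fourier inversion gives $M\le(mc^{-m})^{d-1}$. So $\Lambda(Y)$ is $C^m$-interpolating. Taking the largest $m$ with $C^m\le\kappa$ proves (ii). \qed

\section{Rotating the clusters}\label{s_rot}

\subsection{Formulation of the result}

Let $A$ be the separated set fixed above. Given unit vectors $e_a$, $a\in A$, we replace each point of $A$ by a small regular $m$-gon:
\[
\Lambda=\{\ph_a(xe_a):\ a\in A,\ x^m=\eps^m\},\qquad0<\eps\le1/4 .
\]
Changing $e_a$ rotates the polygon about $a$ and moves its vertices by at most $2\eps$.

\begin{theorem}\label{t_rot}
There is $m_0=m_0(d,p,\alpha)$ such that the following holds for all $m\ge m_0$ and $0<\eps\le1/4$.
\begin{itemize}
\item If $e_a\perp a$ for all $a\in A$, then $\Lambda$ is interpolating for $A^p_\alpha$.
\item If $e_a=a/|a|$ for all $a\in A$, then $\Lambda$ is sampling for $A^p_\alpha$.
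\end{itemize}
\end{theorem}

One may use a much larger $m$ in the first case than in the second. So the interpolating set can have as many times more points as we wish, in an arbitrarily small neighbourhood of every centre.

\subsection{Proof of Theorem~\ref{t_rot}}

For $u\perp a$ we have $\ph_a(u)=a-\delta(a)^{1/2}u$. So in the first case $\Lambda$ has the form $\Lambda(Y)$ and is interpolating.

Consider the second case. Let $\eta>0$ be small, and let $z=|z|\zeta$ with $\zeta\in\spd$. Take the least $j$ with $18\theta^j\le\eta^2\delta(z)$, and take $a$ from Lemma~\ref{l_net}(b). Then $\tau(z,a)\ge c(\eta)>0$. By \eqref{e_lines}, the line $\C a$ contains a point $z'$ with $\rho(z,z')\le\eta$. Thus $z'=\ph_a(x'e_a)$, where $|x'|\le r_1$ for some $r_1=r_1(\eta)\in(1/2,1)$. Put $r_2=(1+r_1)/2$.

Let $f\in A^p_\alpha$ and $g(x)=f(\ph_a(xe_a))$. Let $P$ be the polynomial of degree less than $m$ that agrees with $g$ at the roots of $x^m=\eps^m$. Hermite's formula reads
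\[
g(x')-P(x')=\frac1{2\pi i}\int_{|x|=r_2}\frac{(x')^m-\eps^m}{x^m-\eps^m}\,\frac{g(x)}{x-x'}\,dx .
\]
Hence, for some $r_3=r_3(\eta)<1$,
\[
|f(z')|\le C(\eta)\Big(\frac{r_1}{r_2}\Big)^m\sup_{B(z,r_3)}|f|+C(m,\eps)\max_{\Lambda\cap B(z,r_3)}|f| .
\]
Combine this with \eqref{e_osc}, integrate in $z$, and use \eqref{e_max}. We obtain
\[
\|f\|_\alpha^p\le\Big(C\eta^p+C(\eta)\Big(\frac{r_1}{r_2}\Big)^{mp}\Big)\|f\|^p_\alpha+C(\eta,m,\eps)\sum_{b\in\Lambda}|f(b)|^p\delta(b)^k .
\]
Choose first $\eta$ and then $m_0$ so that the coefficient of $\|f\|_\alpha^p$ on the right is at most $1/2$ for $m\ge m_0$. This proves the reverse Carleson inequality. The direct one holds because $\Lambda$ is separated. \qed

\section{Concluding remarks and open problems}\label{s_rem}

\subsection{The two kinds of density}

For $d=1$, letting $s\to0$ in Corollary~\ref{c_suff} recovers Seip's sufficient condition with its exact constant. For $d\ge2$ the power $s^{2-2d}$ cannot be improved. Indeed, for a maximal $3s$-separated set $Y$, the set $\Lambda(Y)$ of Section~\ref{s_interp} has $D^-\gtrsim s^{2-2d}$. It is interpolating, so some $f\not\equiv0$ in $A^p_\alpha$ vanishes at all its points except one point $a$. Then $(z_1-a_1)f$ vanishes on all of it, and the set is not sampling.

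Unlike Seip's densities, the densities of Theorem~\ref{t_char} can depend on $p$. Restriction to a disc through the origin maps $A^p_\alpha(\bd)$ onto $A^p_{\alpha+d-1}(B_1)$. So, if $\Lambda$ is a separated subset of this disc with one-dimensional upper density $D$, then Seip's theorem and Theorem~\ref{t_char} give $\E_p^+(\Lambda)=\max\{0,D-(d-1)/p\}$.

The examples of Sections~\ref{s_samp}--\ref{s_rot} single out the direction towards the origin, which the orbit of a cocompact group cannot do.

\begin{problem}
Compute $\E_p^\pm$ for a generic orbit of a cocompact group of automorphisms of $\bd$. Are the two densities equal when $p=2$?
\end{problem}

\subsection{Other domains}

Our constructions rely on complex lines through the origin and on hyperplane sections of the ball.

\begin{problem}
Do Theorems~\ref{t_samp} and~\ref{t_interp} hold, with the same exponents, in every smoothly bounded strictly pseudoconvex domain? What are the corresponding laws in bounded symmetric domains of higher rank?
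\end{problem}

\end{document}
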